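\documentclass[12pt,a4paper]{article}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\newcommand{\E}{\mathbb{E}}
\newcommand{\Ent}{\mathrm{Ent}_\mu}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\wick}[1]{{:}\,#1\,{:}}
\def\qed{\hfill$\square$\medskip}

\begin{document}
\title{Coercive Inequalities for $P(\phi)_2$ and Vector $\phi^4_3$ Fields.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

This paper concerns coercive inequalities for the measures of Euclidean quantum field theory on a torus of dimension $d=2$ or $3$. Formally these are
$$
d\mu\ \propto\ \exp\Big(-\int\big(\tfrac12|\partial\phi|^2+\tfrac12|\phi|^2+P(\phi)\big)\,dx\Big)\,d\phi ,
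$$
where $\phi$ takes values in $\mathbb{R}^N$ and $P$ is a polynomial of even degree $p\ge4$. We are interested in the Log-Sobolev inequality of Gross \cite{Gr},
\begin{equation}\tag{\textbf{LS}$_2$}
\Ent f^2\equiv\mu f^2\log\frac{f^2}{\mu f^2}\le C\,\mu\|\nabla f\|_{L^2}^2 ,
\end{equation}
and in its stronger relative (\cite{BL}, \cite{BZ})
\begin{equation}\tag{\textbf{LS}$_q$}
\Ent|f|^q\le C\,\mu\|\nabla f\|_{L^q}^q,\qquad \frac1p+\frac1q=1 .
\end{equation}
The measure is defined on a lattice of spacing $1/L$, with counterterms added to $P$, and the problem is to find a constant $C$ independent of $L$. The counterterms diverge and are not convex. For this reason the criteria of Bakry--\'Emery \cite{BE} and Holley--Stroock \cite{HoS} give no such constant.

Much has been learnt about these measures from the associated Langevin dynamics. Its solutions forget the size of their initial data in finite time \cite{MW}. For scalar fields on the two-dimensional torus it mixes exponentially in total variation \cite{TW}. For the quartic model with large mass or small coupling there are gradient bounds and a Poincar\'e inequality \cite{KT}, as well as ergodicity in infinite volume \cite{DHYZ}. Hairer and Steele \cite{HS} showed that the scalar $\phi^4_3$ field has tails of order $e^{-ct^4}$.

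For the Log-Sobolev inequality the decisive step was the multiscale criterion of Bauerschmidt and Bodineau \cite{BB}, who applied it to the sine-Gordon model (see also the survey \cite{BBD}). The closest result to ours is due to Bauerschmidt and Dagallier \cite{BD}. They proved (LS$_2$) for the scalar $\phi^4_2$ and $\phi^4_3$ measures, at every coupling in finite volume, and uniformly in the volume when the susceptibility is bounded. Their proof controls an arbitrary external field through a correlation inequality for the Ising model \cite{DSS}. No such inequality is available for a general polynomial or for a field with several components. To our knowledge, (LS$_2$) at arbitrary coupling has remained open for the general $P(\phi)_2$ model and for the $O(N)$ models with $N\ge2$.

We solve this problem on the torus. Let $N$ be arbitrary and let the leading part of $P$ be positive away from the origin. In dimension two there is no other assumption. In dimension three $P$ is of degree four and has no cubic part. We show (Theorem \ref{main}) that \emph{both (LS$_2$) and (LS$_q$) hold uniformly in the lattice spacing, at every coupling}. Moreover the transition density $k_t$ of the Langevin dynamics with respect to $\mu$ satisfies, again uniformly,
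$$
\sup_{\phi,\psi}k_t(\phi,\psi)\le\exp\big(C+Ct^{-p/(p-2)}\big).
$$
As far as we know, (LS$_q$) and this ultracontractive bound are new even for the scalar quartic models. Our constants depend on the size of the torus. This cannot be avoided in the presence of a phase transition, and we do not address uniformity in the volume at weak coupling.

The method comes from the work of Hebisch and Zegarli\'nski \cite{HZ} on measures $e^{-\beta\varrho^p}d\lambda$, where $\varrho$ is the distance from a point in a metric space. Integrating by parts in the radial direction, they obtain a U-bound
$$
\mu\big(|f|^q\varrho^p\big)\le C\mu|\nabla f|^q+D\mu|f|^q ,
$$
and they combine it with local inequalities to reach (LS$_q$). For a quantum field this cannot be copied literally, since both $\int|\phi|^p$ and the divergence of the radial vector field become infinite. We write a sample of $|f|^q\mu$ as a Gaussian field plus a shift, using F\"ollmer's drift \cite{Fo}, and take the radial direction \emph{in the space of drifts}. Along every line in that space the relevant free energy is a polynomial of degree $p$, so an estimate of its values is also an estimate of its derivative. This gives a U-bound in Section 2. The same observation, applied pathwise, gives a substitute for the local Poincar\'e inequality in Section 3. The coercive inequalities follow in Section 4.

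In Sections 5 and 6 we prove the required estimate of the free energy. For a scalar field with a Fourier cutoff, estimates of this kind are due to Barashkov and Gubinelli \cite{BG}, and we use their change of drift. We give a complete proof for vector fields on the lattice, in which conditioning on an intermediate scale takes the place of paracontrolled calculus. Section 7 collects the results and passes to the continuum limit. The Appendix shows that $q$ cannot be lowered.

\section{U-Bounds.}

Fix $d\in\{2,3\}$, $N\ge1$, an even $p\ge4$, and $q=p/(p-1)$. Let $U$ be a homogeneous polynomial of degree $p$ on $\mathbb{R}^N$, positive away from the origin. Thus $U(z)$ is comparable to $|z|^p$.

For an integer $L\ge2$ put $\Lambda=(L^{-1}\mathbb{Z}/\mathbb{Z})^d$ and $\int F=L^{-d}\sum_{x\in\Lambda}F(x)$. This probability measure defines norms $\|\cdot\|_r$ and a scalar product $\langle\cdot,\cdot\rangle$ on the space $\cH$ of fields $\phi:\Lambda\to\mathbb{R}^N$. The gradient $\nabla$ on $\cH$ refers to this scalar product. Let $A=1-\Delta$, with $\Delta$ the nearest neighbour Laplacian of spacing $1/L$, and let $\|\phi\|_{H^s}=\|A^{s/2}\phi\|_2$. We consider probability measures
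$$
d\mu=e^{-V}d\gamma ,
$$
where $\gamma$ is the centred Gaussian measure with covariance $A^{-1}$, and $V$ is a polynomial on $\cH$ with leading part $\int U(\phi)$. The normalising constant is included in $V$. Test functions $f$ are bounded and Lipschitz. \emph{The constants $C,c,C_\varepsilon$ are positive and never depend on $L$.}

For a frequency $k\in(\mathbb{Z}/L\mathbb{Z})^d$ let $|k|$ be its distance from $0$ in the maximum norm. The symbol of $A$ is comparable to $1+|k|^2$. Let $M$ be the least integer with $2^M>L/2$. Put $\Pi_0=0$, and for $1\le n\le M$ let $\Pi_n$ be the projection onto the frequencies $|k|<2^n$. Define
$$
\pi_n=\Pi_{n+1}-\Pi_n,\qquad J_t=A^{-1/2}\pi_n\quad\text{for } n\le t<n+1,\quad 0\le n<M .
$$
The norm of $J_t$ on $L^2$ is at most $C2^{-n}$.

Let $W$ be a standard Brownian motion in $\cH$, with filtration $\cF_t$, and let $Y_t=\int_0^tJ_\tau\,dW_\tau$. Then $Y\equiv Y_M$ has law $\gamma$. A \emph{drift} is a progressively measurable $\cH$-valued process $v$ such that $[v]^2\equiv\int_0^M\|v_t\|_2^2\,dt$ has moments of all orders. We set
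$$
Z(v)=\int_0^MJ_tv_t\,dt,\qquad X(v)=Y+Z(v),
$$
$$
D(v)=V(X(v))+\int_0^M\langle v_t,dW_t\rangle+\tfrac12[v]^2,\qquad \Phi(v)=\E D(v).
$$
Note that $Z_n\equiv\Pi_nZ(v)$ is $\cF_n$-measurable and that $\|Z(v)\|_{H^1}\le[v]$.

A density $\rho$ with respect to $\mu$ is called \emph{regular} if it is smooth, bounded together with its derivatives, and bounded away from zero. The following facts are classical (\cite{Fo}, \cite{BoD}). Their use for the Gaussian Log-Sobolev inequality is in \cite{Le}.

\begin{lemma}\label{drift}
(i) For every drift $v$ and every Borel function $F\ge0$,
\begin{equation}\label{girs}
\E\big(F(X(v))e^{-D(v)}\big)\le\mu F .
\end{equation}
In particular $\Phi(v)\ge0$ and $\E|D(v)|\le\Phi(v)+2$.

(ii) For every regular $\rho$ there is a drift $v^\rho$ such that $X(v^\rho)$ has law $\rho\mu$, $\Phi(v^\rho)=\Ent\rho$, and for every drift $u$
\begin{equation}\label{ibp}
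\frac{d}{d\theta}\Big|_{\theta=0}\Phi(v^\rho+\theta u)=\E\big\langle\nabla\log\rho\,(X(v^\rho)),Z(u)\big\rangle .
\end{equation}
\end{lemma}

\noindent\textit{Proof}: When $[v]$ is bounded, Girsanov's theorem gives equality in (\ref{girs}). The general case follows by stopping and Fatou's lemma. Taking $F=1$ we get $\E e^{-D}\le1$. The last two claims of (i) follow from Jensen's inequality and from $|D|\le D+2e^{-D}$.

For (ii) put $h_t(x)=\E(\rho e^{-V})(x+Y_M-Y_t)$, and consider
$$
dX_t=J_t\,dW_t+J_t^2\nabla\log h_t(X_t)\,dt,\qquad X_0=0 .
$$
The Doob transform of $(Y_t)$ by $h$ is a weak solution on $[0,M]$ with terminal law $\rho\mu$. The coefficients are locally Lipschitz in $x$, so the solution is strong. Put $v^\rho_t=J_t\nabla\log h_t(X_t)$. Differentiating the definition of $h_t$ and using the Markov property, we find
$$
v^\rho_t=J_t\,\E\big((\nabla\log\rho-\nabla V)(X_M)\,\big|\,\cF_t\big).
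$$
Since $\rho\mu$ has all moments, $v^\rho$ is a drift. It\^o's formula for $\log h_t(X_t)$ gives $D(v^\rho)=\log\rho(X_M)$, whence $\Phi(v^\rho)=\Ent\rho$. Finally, the left side of (\ref{ibp}) equals $\E\langle\nabla V(X_M),Z(u)\rangle+\E\int_0^M\langle v^\rho_t,u_t\rangle\,dt$. Inserting the last display gives (\ref{ibp}).
\qed

Until the end of Section 4 we fix $s\in[0,1]$ and assume that there is an affine map $v\mapsto l(v)$ of the set of drifts into itself for which
$$
\cN(v)\equiv\E\Big(\tfrac12[l(v)]^2+\int U(Z(v))\Big)
$$
has the following properties.
\begin{itemize}
\item[(H1)] There is a number $c_L$ such that $|\Phi(v)-\cN(v)-c_L|\le\varepsilon\cN(v)+C_\varepsilon$ for all $\varepsilon>0$ and all drifts $v$.
\item[(H2)] There is a drift $v^\circ$ with $\cN(v^\circ)\le C$.
\item[(H3)] $\E\|Z(v)-Z(v')\|_{H^s}^2\le C(1+\cN(v)+\cN(v'))$ for all drifts $v,v'$.
\end{itemize}
Let $v^{\mathbf 1}$ be the drift of the constant density. Since $\Phi(v^{\mathbf 1})=0$ and $\Phi(v^\circ)\ge0$, (H1) and (H2) give $|c_L|\le C$. We may therefore take $c_L=0$. As $l$ and $Z$ are affine and $U$ is comparable to a convex function, we also have
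\begin{equation}\label{conv}
\cN((1-\theta)v+\theta v')\le C(\cN(v)+\cN(v')),\qquad 0\le\theta\le1 .
\end{equation}

We treat two cases together. The symbols $(r,r',\|\cdot\|,\|\cdot\|_*)$ stand either for $(q,p,\|\cdot\|_p,\|\cdot\|_q)$ or for $(2,2,\|\cdot\|_{H^s},\|\cdot\|_{H^{-s}})$. In both cases
\begin{equation}\label{shift}
\E\|Z(v)-Z(v')\|^{r'}\le C(1+\cN(v)+\cN(v')).
\end{equation}

\begin{theorem}\label{ubound}
For every regular density $\rho$,
\begin{equation}\label{U}
\cN(v^\rho)\le C\,\mu\big(\rho\,\|\nabla\log\rho\|_*^r\big)+C .
\end{equation}
\end{theorem}

\noindent\textbf{Remark}: For $\rho=f^q$ this bounds $\E\|Z(v^\rho)\|_p^p$ by $C\mu\|\nabla f\|_q^q+C\mu f^q$. It is the U-bound of \cite{HZ}, with the size of the shift in place of the distance.

\medskip
\noindent\textit{Proof}: Write $v=v^\rho$ and consider the ray $v_\theta=v^\circ+\theta(v-v^\circ)$. The function $R(\theta)=\Phi(v_\theta)-\cN(v_\theta)$ is a polynomial of degree at most $p$. By (H1), (H2) and (\ref{conv}), on $[0,1]$ we have $|R|\le C\varepsilon\cN(v)+C_\varepsilon$. All norms on the polynomials of degree at most $p$ are equivalent, so a bound of the same form holds for $|R'(1)|$.

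Let $l,Z$ belong to $v$ and let $l^\circ,Z^\circ$ belong to $v^\circ$. Euler's identity $z\cdot U'(z)=pU(z)$ and Young's inequality give
\begin{align*}
\frac{d}{d\theta}\Big|_{\theta=1}\cN(v_\theta)
&=\E\Big(\int_0^M\langle l_t,l_t-l_t^\circ\rangle\,dt+\int\big(pU(Z)-U'(Z)\cdot Z^\circ\big)\Big)\\
&\ge\cN(v)-C\cN(v^\circ).
\end{align*}
Choosing $\varepsilon$ small and applying (\ref{ibp}) with $u=v-v^\circ$, we obtain
$$
\tfrac12\cN(v)-C\le\frac{d}{d\theta}\Big|_{\theta=1}\Phi(v_\theta)=\E\big\langle\nabla\log\rho\,(X(v)),Z-Z^\circ\big\rangle .
$$
By Young's inequality and (\ref{shift}), the right side is at most
$$
\tfrac14\cN(v)+C+C\,\E\|\nabla\log\rho\,(X(v))\|_*^r .
$$
Since $X(v)$ has law $\rho\mu$, the theorem follows.
\qed

By (H1), $\Ent\rho=\Phi(v^\rho)\le2\cN(v^\rho)+C$. Hence
\begin{equation}\label{defrho}
\Ent\rho\le C\,\mu\big(\rho\,\|\nabla\log\rho\|_*^r\big)+C .
\end{equation}
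For smooth $f$ take $\rho$ proportional to $(f^2+\delta)^{r/2}$ and let $\delta\to0$. After mollification this yields the following.

\begin{corollary}\label{defective}
For every $f$ we have $\ \Ent|f|^r\le C\mu\|\nabla f\|_*^r+C\mu|f|^r$.
\end{corollary}

\section{Poincar\'e Inequality.}

For an irreducible Dirichlet form the last term in Corollary \ref{defective} (with $r=2$) can always be removed \cite{Wa}, but that argument gives no control in $L$. We prove instead a uniform weak inequality, of the type studied in \cite{RW}.

\begin{theorem}\label{weak}
For every $\delta>0$ there is $C_\delta$ such that, for every $f$,
$$
\mu|f-\mu f|\le C_\delta\,\mu\|\nabla f\|_*+\delta\,(\sup f-\inf f).
$$
\end{theorem}

\noindent\textit{Proof}: We may assume that $f$ is smooth. Let $g$ be smooth with bounded derivatives and $|g|\le1$. Then $\rho=1+\frac14(g-\mu g)$ is a regular density and $\Ent\rho\le\log\frac32$. Put
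$$
u_\theta=(1-\theta)v^{\mathbf 1}+\theta v^\rho,\qquad 0\le\theta\le1 .
$$
By (H1), $\cN(u_0)+\cN(u_1)\le C$. Using (\ref{conv}) and (H1) again we get $\Phi(u_\theta)\le C$, and so $\E|D(u_\theta)|\le C$ by Lemma \ref{drift}.

Almost surely $\theta\mapsto D(u_\theta)$ is a polynomial of degree at most $p$. Interpolating at $p+1$ fixed points, we conclude that $\E\sup_{0\le\theta\le1}|D(u_\theta)|\le C$. Together with (\ref{shift}), this shows that the event
$$
S=\Big\{\sup_{0\le\theta\le1}D(u_\theta)\le R,\quad \|Z(u_1)-Z(u_0)\|\le R\Big\}
$$
has probability at least $1-C/R$. On $S$ we integrate along the segment $X(u_\theta)$ and use $1\le e^{R-D(u_\theta)}$. By (\ref{girs}),
\begin{align*}
\tfrac14\mu\big(g(f-\mu f)\big)&=\E\big(f(X(u_1))-f(X(u_0))\big)\\
&\le R\int_0^1\E\big(1_S\|\nabla f(X(u_\theta))\|_*\big)\,d\theta+\frac CR(\sup f-\inf f)\\
&\le Re^R\mu\|\nabla f\|_*+\frac CR(\sup f-\inf f).
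\end{align*}
It remains to take the supremum over $g$ and to choose $R$ large.
\qed

\begin{theorem}\label{poinc}
If $m_f$ is a median of $f$, then $\ \mu|f-m_f|^r\le C\mu\|\nabla f\|_*^r$.
\end{theorem}

\noindent\textit{Proof}: We treat the positive and negative parts of $f-m_f$ separately. It is then enough to show that $\mu\|\nabla g\|_*^r\ge c$ whenever $g\ge0$, $\mu g^r=1$ and $\mu(g=0)\ge\frac12$. We may suppose that $\mu\|\nabla g\|_*^r\le1$.

Corollary \ref{defective} gives $\mu(g^r\log_+g^r)\le C$. Hence there is a constant $R$ with $\mu(g^r1_{g>R})\le\frac12$. For $\bar g=\min(g,R)$ we obtain
$$
\mu|\bar g-\mu\bar g|\ge\tfrac12\mu\bar g\ge\tfrac12R^{1-r}\mu\bar g^r\ge\tfrac14R^{1-r}.
$$
Theorem \ref{weak} with $\delta=R^{-r}/8$ now yields $\mu\|\nabla g\|_*\ge\mu\|\nabla\bar g\|_*\ge c$, and Jensen's inequality ends the proof.
\qed

\section{From U-Bounds to Coercive Inequalities.}

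\subsection{Log-Sobolev inequalities.}

The next step is a version of the argument of Rothaus \cite{Ro}; see also \cite{BZ}.

\begin{theorem}\label{tight}
For every $f$ we have $\ \Ent|f|^r\le C\mu\|\nabla f\|_*^r$.
\end{theorem}

\noindent\textit{Proof}: We may take $f\ge0$ and $\mu f^r=1$. Put $g=|f-1|$. Since $1<r\le2$, for all $x\ge0$
$$
x^r\log x^r-x^r+1\le C|x-1|^r\big(1+\log_+|x-1|^r\big).
$$
As $\mu g^r\le2^r$, we also have $\mu(g^r\log_+g^r)\le\Ent g^r+C\mu g^r$. With Corollary \ref{defective} these two bounds give
$$
\Ent f^r\le C\,\Ent g^r+C\mu g^r\le C\mu\|\nabla f\|_*^r+C\mu g^r .
$$
By the triangle inequality $|m_f-1|\le\|f-m_f\|_{L^r(\mu)}$. Thus $\mu g^r\le2^r\mu|f-m_f|^r$, and Theorem \ref{poinc} applies.
\qed

\begin{corollary}\label{conc}
If $\|\nabla F\|_q\le1$, then $\mu(F-\mu F\ge t)\le e^{-ct^p}$ for all $t>0$.
\end{corollary}

\noindent\textit{Proof}: This is Herbst's argument. By truncation we may assume that $F$ is bounded. Theorem \ref{tight} with $r=q$ and $f=e^{\tau F/q}$ gives $\frac{d}{d\tau}\big(\tau^{-1}\log\mu e^{\tau F}\big)\le C\tau^{q-2}$. Hence $\log\mu e^{\tau(F-\mu F)}\le C\tau^q$, and Chebyshev's inequality gives the claim.
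\qed

\subsection{Ultracontractivity.}

The Dirichlet form $\mu\|\nabla f\|_2^2$ is that of the Langevin dynamics
$$
d\phi_t=-(A\phi_t+\nabla V(\phi_t))\,dt+\sqrt2\,dW_t .
$$
Let $k_t$ be its transition density with respect to $\mu$. Let $0=\lambda_0<\lambda_1\le\dots$ be the eigenvalues of the form.

\begin{theorem}\label{ultra}
Put $\alpha=p/(p-2)$. For all $\varepsilon>0$ and all $f$,
\begin{equation}\label{super}
\Ent f^2\le\varepsilon\,\mu\|\nabla f\|_2^2+C(1+\varepsilon^{-\alpha})\,\mu f^2 .
\end{equation}
Moreover $\sup k_t\le\exp(C+Ct^{-\alpha})$ for $t>0$, $\ \sup|k_t-1|\le Ce^{-ct}$ for $t\ge1$, and $\lambda_j\ge c\,(\log(1+j))^{2/q}$.
\end{theorem}

\noindent\textbf{Remark}: The exponent $\alpha$ is the one found in \cite{KKR} for the measure $e^{-|x|^p}dx$ in finite dimension.

\medskip
\noindent\textit{Proof}: Apply (\ref{defrho}) with $r=q$ to $\rho=f^2$, where $\mu f^2=1$. Since $\|\cdot\|_q\le\|\cdot\|_2$, Jensen's inequality gives
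$$
\Ent f^2\le C+C\big(\mu\|\nabla f\|_2^2\big)^{q/2}.
$$
As $q/(2-q)=\alpha$, Young's inequality and approximation give (\ref{super}).

We use the theorem of Davies and Simon (\cite{DS}; \cite[Sections 2.2--2.3]{Da}). It states that if a symmetric Markov semigroup satisfies (\ref{super}) for all $\varepsilon>0$, then its norm from $L^1$ to $L^\infty$ is at most $\exp(C'+C't^{-\alpha})$, where $C'$ depends only on $C$ and $\alpha$. This is the first bound on $k_t$.

Theorem \ref{poinc} gives $\lambda_1\ge c$. Hence $\sup|k_t-1|\le e^{-c(t-1)}\sup k_1$ for $t\ge1$. Finally $(1+j)e^{-t\lambda_j}\le\int k_t(\phi,\phi)\,d\mu\le\exp(C+Ct^{-\alpha})$. Taking $t=\lambda_j^{-1/(1+\alpha)}$ gives the last claim, because $\alpha/(1+\alpha)=q/2$.
\qed

\section{Polynomial Interactions in Dimension Two.}

We begin with some estimates valid for $d=2$ and $d=3$. Let $\Gamma_t(x-y)$ be the covariance of one component of $Y_t$. For $t\le n+1$ we have $\Gamma_t(0)\le C(1+n)$ if $d=2$, and $\Gamma_t(0)\le C2^n$ if $d=3$.

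For a polynomial $F$ on $\mathbb{R}^N$, the Wick ordering of variance $\tau$ is $\wick{F}=e^{-\frac\tau2\Delta_{\mathbb{R}^N}}F$. A Gaussian field is always ordered with its own variance, and $\phi$ with variance $\Gamma_M(0)$. Then $\wick{F(Y_t(x))}$ is a martingale.

The usual bound for the $L^1$ norm of the Dirichlet kernel gives, for $1\le j\le\infty$,
\begin{equation}\label{leb}
\|\Pi_nF\|_j\le C(1+n)^d\|F\|_j .
\end{equation}

\begin{lemma}\label{sup}
For $0\le n<M$ let $F^n$ be a random field with frequencies in $\{|k|\le C2^n\}$. Suppose that its values lie in the Wiener chaoses of order at most $p$ and that $\E|F^n(x)|^2\le\beta_n^2$. Then for every $\kappa>0$ there is a random variable $Q\ge1$, with all moments bounded uniformly in $L$, such that
$$
\|F^n\|_\infty\le Q\,2^{\kappa n}\beta_n\qquad\text{for all } n.
$$
If $F^n$ is the final value of a continuous martingale, the bound may be taken to hold for its earlier values too.
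\end{lemma}

\noindent\textit{Proof}: Let $j>d/\kappa$ be even. Apply the Cauchy--Schwarz inequality to the Fourier series of the $(j/2)$-th power of a component of $F^n$. This gives $\|F^n\|_\infty\le C_j2^{nd/j}\|F^n\|_j$. By Gaussian hypercontractivity, $\E\|F^n\|_j^j\le C_j\beta_n^j$. Thus $Q=1+\sum_n2^{-\kappa n}\beta_n^{-1}\|F^n\|_\infty$ has bounded $j$-th moment for every such $j$. The last claim follows from Doob's inequality.
\qed

Now let $d=2$. Let $P$ be any polynomial on $\mathbb{R}^N$ with leading part $U$, and put
\begin{equation}\label{V2}
V(\phi)=\int\wick{P(\phi)}+\mathrm{const}.
\end{equation}

\begin{theorem}\label{two}
The potential (\ref{V2}) satisfies (H1)--(H3) with $l(v)=v$ and $s=1$.
\end{theorem}

\noindent\textit{Proof}: (H2) holds with $v^\circ=0$, and (H3) follows from $\|Z(v)\|_{H^1}\le[v]$.

To prove (H1), write $Z=Z(v)$ and $\Xi=1+[v]^2+\|Z\|_p^p$. By Taylor's formula,
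$$
\wick{P(Y+Z)}=\sum_\nu G_M^\nu Z^\nu,\qquad G_t^\nu=\frac1{\nu!}\,\wick{\partial^\nu P(Y_t)} ,
$$
where $\nu$ runs over multi-indices. The term $\nu=0$ does not depend on $v$, and the terms with $|\nu|=p$ add up to $U(Z)$. Let $1\le|\nu|<p$. Since $G^\nu$ is a martingale and $Z_n$ is $\cF_n$-measurable,
$$
\E\int G_M^\nu Z^\nu=\E\int G_0^\nu Z^\nu+\sum_{n<M}\E\int(G_{n+1}^\nu-G_n^\nu)(Z^\nu-Z_n^\nu).
$$
Here $G_0^\nu$ is a constant, so the first term is at most $C\,\E\,\Xi^{1-1/p}$ in absolute value. By Lemma \ref{sup}, $\|G_{n+1}^\nu-G_n^\nu\|_\infty\le CQ2^{n/(2p)}$. We also have the pointwise bound
$$
|Z^\nu-Z_n^\nu|\le C(|Z|+|Z_n|)^{|\nu|-1/p}\,|Z-Z_n|^{1/p}.
$$
Using H\"older's inequality, (\ref{leb}) and $\|Z-Z_n\|_2\le C2^{-n}[v]$, we get
$$
\|Z^\nu-Z_n^\nu\|_1\le C(1+n)^{2p}\,2^{-n/p}\,\Xi^{1-1/(2p)} .
$$
Summation over $n$ and $\nu$ gives $|\Phi(v)-\cN(v)-c_L|\le C\,\E\big(Q\,\Xi^{1-1/(2p)}\big)$. Since $\E\,\Xi\le C(1+\cN(v))$, Young's inequality gives (H1).
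\qed

\section{Quartic Interactions in Dimension Three.}

Let $d=3$ and $p=4$. Write $U(z)=\frac1{24}\sum g_{ijkl}z_iz_jz_kz_l$ with a symmetric tensor $g$, and let $P_0$ be any polynomial of degree at most two. Define
$$
\Sigma_{ij}=\sum_{k,l,h}g_{iklh}\,g_{jklh},\qquad \sigma_t=\frac16\int\Gamma_t^3,\qquad \sigma=\sigma_M ,
$$
\begin{equation}\label{V3}
V(\phi)=\int\wick{(U+P_0)(\phi)}+\frac\sigma2\langle\phi,\Sigma\phi\rangle+\mathrm{const}.
\end{equation}
This is the usual renormalisation. The $O(N)$ model is the case $U(z)=\frac\lambda4|z|^4$. For $N=1$ it gives $\sigma\Sigma=6\lambda^2\int\Gamma_M^3$.

Throughout this section $n=\lfloor t\rfloor$ and $m=\lfloor3n/5\rfloor$. Put
$$
a_t=\wick{U'(Y_t)},\qquad b_t=\wick{U''(Y_t)},\qquad \Psi=-\int_0^MJ_t^2a_t\,dt .
$$
Thus $a_t$ is a vector field and $b_t$ is a field of symmetric matrices. For a drift $v$ write $Z=Z(v)$ and $K=Z-\Psi$, and let $\Psi_j=\Pi_j\Psi$ and $K_j=\Pi_jK$. Following \cite{BG}, we define
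\begin{equation}\label{l}
l(v)_t=v_t+J_t(a_t+b_tZ_n).
\end{equation}

\begin{theorem}\label{three}
The potential (\ref{V3}) satisfies (H1)--(H3) with the map (\ref{l}) and any $s\in[0,1)$.
\end{theorem}

Fix $0<\kappa\le\frac1{100}$ with $\kappa<1-s$. By translation invariance,
$$
\E|\pi_j\Psi(x)|^2=\E\|\pi_j\Psi\|_2^2\le C2^{-4j}2^{3j}.
$$
Lemma \ref{sup} therefore gives, for $0\le j<M$ and $\tau\le j+1$,
\begin{equation}\label{noise}
\begin{aligned}
\|Y_\tau\|_\infty&\le Q2^{(1/2+\kappa)j},&\qquad \|b_\tau\|_\infty&\le Q2^{(1+\kappa)j},\\
\|a_\tau\|_\infty&\le Q2^{(3/2+\kappa)j},&\qquad \|\pi_j\Psi\|_\infty&\le Q2^{(-1/2+\kappa)j}.
\end{aligned}
\end{equation}
We write $F\lesssim G$ for $F\le CQ^CG$.

The counterterm enters only through the next lemma. Let $\tilde Y=Y_t-Y_m$, which is independent of $\cF_m$, and put $\tilde a=\wick{U'(\tilde Y)}$ and $\tilde b=\wick{U''(\tilde Y)}$.

\begin{lemma}\label{sunset}
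We have $0\le\dot\sigma_t\le C$. If $F$ and $G$ are $\cF_m$-measurable fields in the range of $\Pi_m$, then
$$
\Big|\E\big(\langle J_t(\tilde bF),J_t(\tilde bG)\rangle\,\big|\,\cF_m\big)-\dot\sigma_t\langle F,\Sigma G\rangle\Big|\le C2^{m-n}\|F\|_2\|G\|_2 .
$$
\end{lemma}

\noindent\textit{Proof}: Let $w_t(k)\ge0$ be the Fourier coefficients of $\Gamma_t$, and let $\tilde w=w_t-w_m$. Then
$$
\sup\dot w_t\le C2^{-2n},\qquad \sum w_t\le C2^n,\qquad \sum w_m\le C2^m .
$$
In particular $\dot\sigma_t=\frac12(\dot w_t*w_t*w_t)(0)$ lies in $[0,C]$. If $m=0$ there is nothing more to prove, so assume $1\le m\le n-1$.

Wick's formula gives $\E\,\tilde b(x)\tilde b(y)=\frac12\Sigma\,(\Gamma_t-\Gamma_m)^2(x-y)$. Hence the conditional expectation equals $\langle F,\Sigma R\,G\rangle$, where $R$ is the Fourier multiplier with symbol $\frac12\dot w_t*\tilde w*\tilde w$. Replacing both factors $\tilde w$ by $w_t$ changes this symbol by at most $C2^{-2n}2^n2^m$.

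It remains to compare the values of $\dot w_t*w_t*w_t$ at $0$ and at a frequency $|k|<2^m$. Their difference is at most
$$
\sum_j|\dot w_t(j+k)-\dot w_t(j)|\,(w_t*w_t)(j).
$$
Only $|j|\ge2^{n-1}$ contribute. For these, $(w_t*w_t)(j)\le C2^{-n}$, by the elementary bound $\sum_i(1+|i|)^{-2}(1+|j-i|)^{-2}\le C(1+|j|)^{-1}$. A shift by a unit vector changes $\dot w_t$ by at most $C2^{-3n}$ at the $C2^{3n}$ inner points of its support, and by at most $C2^{-2n}$ at the $C2^{2n}$ points along the boundary. Therefore $\sum_j|\dot w_t(j+k)-\dot w_t(j)|\le C|k|\le C2^m$, and the lemma follows.
\qed

\noindent\textit{Proof of Theorem \ref{three}}:

\emph{Step 1. Regularity of the shift, and (H3).} Write $l=l(v)$. By (\ref{l}),
$$
\pi_nK=\int_n^{n+1}J_t\big(l_t-J_t(b_tZ_n)\big)\,dt,
$$
and hence
\begin{equation}\label{Kn}
\|\pi_nK\|_2\le C2^{-n}\big([l]+Q2^{\kappa n}\|Z\|_2\big).
\end{equation}
Thus $\|K\|_{H^s}\le C([l]+Q\|Z\|_2)$. Since $\Psi$ does not depend on $v$, this proves (H3).

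Put $\Xi=1+[l]^2+\|Z\|_4^4$ and $\xi=\Xi^{0.49}$. By (\ref{Kn}), $\|\pi_jK\|_2\lesssim2^{-(1-\kappa)j}\Xi^{1/2}$. On the other hand $\|\pi_jK\|_2\le\|Z\|_2+\|\Psi\|_2\lesssim\Xi^{1/4}$. We take the geometric mean of these bounds with weights $0.95$ and $0.05$, and use (\ref{noise}) for $\Psi$. For $0\le j\le M$ this gives
\begin{equation}\label{tails}
\|K-K_j\|_2\lesssim2^{-0.9j}\xi,\qquad \|Z-Z_j\|_2\lesssim2^{-0.4j}\xi .
\end{equation}
For a constant matrix $B$ of bounded norm, decomposition into frequency blocks then gives
\begin{equation}\label{YK}
|\langle Y-Y_j,BK\rangle|\lesssim\sum_{i\ge j}2^{(1/2+\kappa)i}2^{-0.9i}\xi\lesssim2^{-0.3j}\xi .
\end{equation}

\emph{Step 2. (H2).} As in \cite{BG}, we switch off the second correction in (\ref{l}) when the noise is large. Define $v^\circ$ successively on the intervals $[n,n+1)$ by
$$
v^\circ_t=-J_ta_t-1_{\{\|b_t\|_\infty\le2^{9n/8}\}}\,J_t(b_tZ_n),\qquad Z_n=\Pi_nZ(v^\circ).
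$$
Since $\|\pi_nF\|_4\le C2^{3n/4}\|F\|_2$, we have
$$
\|Z_{n+1}\|_4\le(1+C2^{-n/8})\|Z_n\|_4+\|\pi_n\Psi\|_4 .
$$
So $\|Z_n\|_4\le CQ$ for every $n\le M$. Further, $l(v^\circ)_t$ vanishes unless $\|b_t\|_\infty>2^{9n/8}$, and in that case $Q\ge2^{n/10}$. Hence $\|l(v^\circ)_t\|_2\le CQ^32^{(\kappa-1/10)n}$, and $\cN(v^\circ)\le C$.

\emph{Step 3. Completing the square.} We have
$$
\int\wick{U(Y+Z)}=\int\wick{U(Y)}+\langle a_M,Z\rangle+\tfrac12\langle Z,b_MZ\rangle+\langle Y,U'(Z)\rangle+\int U(Z).
$$
Now $\frac12\langle Z,b_MZ\rangle=\sum_j\big(\langle b_MZ_j,\pi_jZ\rangle+\frac12\langle\pi_jZ,b_M\pi_jZ\rangle\big)$. Since $a$ and $b$ are martingales,
\begin{multline*}
\E\big(\langle a_M,Z\rangle+\tfrac12\langle Z,b_MZ\rangle\big)\\
=\E\int_0^M\langle J_t(a_t+b_tZ_n),v_t\rangle\,dt+\tfrac12\sum_j\E\langle\pi_jZ,b_{j+1}\pi_jZ\rangle .
\end{multline*}
We add $\frac12\E[v]^2$ and complete the square using (\ref{l}). Up to a number not depending on $v$, it follows that $\Phi(v)-\cN(v)=\E(T_1+T_2+T_3+T_4)$, where
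\begin{align*}
T_1&=\tfrac12\sum_j\langle\pi_jZ,b_{j+1}\pi_jZ\rangle+\langle Y,P_0''Z\rangle+\int P_0(Z),\\
T_2&=\tfrac\sigma2\langle Z,\Sigma Z\rangle-\tfrac12\int_0^M\|J_t(b_tZ_n)\|_2^2\,dt,\\
T_3&=\sigma\langle Y,\Sigma Z\rangle-\int_0^M\langle J_ta_t,J_t(b_tZ_n)\rangle\,dt,\\
T_4&=\langle Y,U'(Z)\rangle .
\end{align*}
Call a term \emph{negligible} if its expectation differs from a number not depending on $v$ by at most $C\,\E(Q^C\Xi^{0.99})$. By Young's inequality, (H1) follows once all four terms are shown to be negligible. Note that $\xi^2\le\xi\,\Xi^{1/2}=\Xi^{0.99}$.

\emph{Step 4. The term $T_1$.} Replacing $Z$ by $\Psi$ changes the $j$-th summand by
$$
\tfrac12|\langle\pi_jK,b_{j+1}\pi_j(Z+\Psi)\rangle|\lesssim2^{(1+\kappa-0.9-0.4)j}\xi^2,
$$
which is summable. Also $|\langle Y,P_0''K\rangle|\lesssim\xi$ by (\ref{YK}), and $|\int P_0(Z)|\lesssim\xi^2$. So $T_1$ is negligible.

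\emph{Step 5. The term $T_2$.} The binomial formula for Wick products gives
\begin{equation}\label{binom}
a_t=\tilde a+\tilde bY_m+b_m\tilde Y+a_m,\qquad b_t=\tilde b+\beta+b_m ,
\end{equation}
where $\beta_{ij}=\sum_{k,h}g_{ijkh}(Y_m)_k\tilde Y_h$. Conditionally on $\cF_m$, terms of different degree in $\tilde Y$ are orthogonal. By (\ref{noise}),
$$
\|\beta\|_\infty+\|b_m\|_\infty\lesssim2^{(1/2+\kappa)(m+n)}.
$$

Replacing $Z_n$ by $Z_m$ changes $\|J_t(b_tZ_n)\|_2^2$ by $\lesssim2^{2\kappa n-0.4m}\xi^2$. Next,
$$
\E\|J_t(b_tZ_m)\|_2^2=\E\|J_t(\tilde bZ_m)\|_2^2+\E\|J_t(\beta Z_m)\|_2^2+\E\|J_t(b_mZ_m)\|_2^2 .
$$
The last two squared norms are $\lesssim2^{m-n+4\kappa n}\xi^2$. By Lemma \ref{sunset}, the first may be replaced by $\dot\sigma_t\langle Z_m,\Sigma Z_m\rangle$ with an error $\lesssim2^{m-n}\xi^2$. All these errors decay geometrically in $n$. Since $\sigma=\int_0^M\dot\sigma_t\,dt$, what is left of $T_2$ is
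$$
\tfrac12\int_0^M\dot\sigma_t\langle Z-Z_m,\Sigma(Z-Z_m)\rangle\,dt .
$$
By (\ref{tails}) this is $\lesssim\xi^2$.

\emph{Step 6. The term $T_3$.} This term is linear in $Z$, so we may replace $Z$ by $K$. Replacing next $K_n$ by $K_m$ changes the integrand by
$$
\lesssim2^{-2n}2^{(5/2+2\kappa)n}2^{-0.9m}\xi\lesssim2^{-0.02n}\xi .
$$
By (\ref{binom}) and orthogonality, $\E\langle J_ta_t,J_t(b_tK_m)\rangle$ equals
$$
\E\langle J_t(\tilde bY_m),J_t(\tilde bK_m)\rangle+\E\langle J_t(b_m\tilde Y),J_t(\beta K_m)\rangle+\E\langle J_ta_m,J_t(b_mK_m)\rangle .
$$
In absolute value the last two scalar products are $\lesssim2^{3m/2-n+4\kappa n}\xi\le2^{-0.06n}\xi$. By Lemma \ref{sunset}, the first may be replaced by $\dot\sigma_t\langle Y_m,\Sigma K_m\rangle=\dot\sigma_t\langle Y_m,\Sigma K\rangle$, with an error satisfying the same bound. What is left of $T_3$ is
$$
\int_0^M\dot\sigma_t\langle Y-Y_m,\Sigma K\rangle\,dt ,
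$$
which is negligible by (\ref{YK}).

\emph{Step 7. The term $T_4$.} Here $n$ is a summation index, and still $m=\lfloor3n/5\rfloor$. Since $\pi_nY=Y_{n+1}-Y_n$ is centred and independent of $\cF_n$,
$$
\E T_4=\sum_n\E\langle\pi_nY,U'(Z)-U'(Z_n)\rangle=\sum_n\E\langle\pi_nY,B_n(Z-Z_n)\rangle ,
$$
where $B_n=\int_0^1U''(Z_n+\theta(Z-Z_n))\,d\theta$. We split $Z-Z_n$ into $K-K_n$ and $\Psi-\Psi_n$.

By (\ref{leb}), $\|B_n\|_2\le C(1+n)^6\,\Xi^{1/2}$. So the first part contributes
$$
\lesssim(1+n)^6\,2^{(1/2+\kappa-0.9)n}\,\xi\,\Xi^{1/2},
$$
which is summable. For the second part we have
$$
\|\pi_nY\|_\infty\|\Psi-\Psi_n\|_\infty\lesssim2^{2\kappa n},\qquad \|B_n-U''(Z_m)\|_1\lesssim2^{-0.4m}\xi^2 .
$$
We may therefore replace $B_n$ by the $\cF_m$-measurable matrix $U''(Z_m)$.

Gaussian integration by parts, together with $\E(b_\tau|\cF_m)=b_m$, gives
$$
\E\big((\pi_nY)_i\,(\Psi-\Psi_n)_j\,\big|\,\cF_m\big)=-\int_n^M\big(\dot\Gamma_\tau\,(\Gamma_{\min(\tau,n+1)}-\Gamma_n)\big)*(b_m)_{ij}\,d\tau .
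$$
The Fourier coefficients of the kernel on the right are at most $\sup\dot w_\tau\sum w_{n+1}\le C2^{-2\tau}2^n$. Thus the $L^2$ norm of the conditional expectation is $\lesssim2^{-n+(1+\kappa)m}$. Since $\|U''(Z_m)\|_2\le C(1+n)^6\,\Xi^{1/2}$, this last contribution is summable as well. Hence $T_4$ is negligible, and (H1) is proved.
\qed

\section{Log-Sobolev Inequalities for Euclidean Fields.}

Theorems \ref{two} and \ref{three} verify the assumptions of Sections 2--4. We arrive at the main result.

\begin{theorem}\label{main}
Let $N\ge1$. Let $\mu=\mu_L$ be the $P(\phi)_2$ measure defined by (\ref{V2}), with $s=1$, or the $\phi^4_3$ measure defined by (\ref{V3}), with any $s\in[0,1)$. There are constants $C,c\in(0,\infty)$, independent of $L$, such that for every bounded Lipschitz function $f$
$$
\Ent f^2\le C\,\mu\|\nabla f\|_{H^{-s}}^2\le C\,\mu\|\nabla f\|_2^2,\qquad \Ent|f|^q\le C\,\mu\|\nabla f\|_q^q .
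$$
The transition density of the Langevin dynamics satisfies
$$
\sup k_t\le\exp\big(C+Ct^{-p/(p-2)}\big)\quad(t>0),\qquad \sup|k_t-1|\le Ce^{-ct}\quad(t\ge1).
$$
Every $F$ with $\|\nabla F\|_q\le1$ satisfies $\mu(F-\mu F\ge t)\le e^{-ct^p}$ for $t>0$.
\end{theorem}

\noindent\textbf{Remark}: The proof uses only a bound on the lower order coefficients of the polynomial. A torus of another size, or another mass in $A$, reduces to our setting by rescaling and by a change of these coefficients which is bounded in $L$.

\medskip
To take the continuum limit, regard a lattice field as a function on $\mathbb{T}^d$ which is constant on each cell. A cylinder function is a function of the form $f(\phi)=F(\phi(h_1),\dots,\phi(h_j))$, with $F\in C_b^1(\mathbb{R}^j)$ and smooth $h_i$. Its gradient is $\nabla f=\sum_i\partial_iF\,h_i$.

\begin{corollary}\label{limit}
The measures $\mu_L$ are tight on the space of distributions on $\mathbb{T}^d$. Every limit point as $L\to\infty$ satisfies (LS$_2$), (LS$_q$) and (\ref{super}) for all cylinder functions.
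\end{corollary}

\noindent\textbf{Remark}: In dimension two the limit is the usual $P(\phi)_2$ measure on the torus (cf.\ \cite{GRS}).

\medskip
\noindent\textit{Proof}: The field $Y+Z(v^{\mathbf 1})$ has law $\mu_L$, and $\cN(v^{\mathbf 1})\le C$. Hence $\mu_L(\phi(h)^2)\le C\|h\|_2^2$, which gives tightness in $H^{-3}$. The lattice gradient of a cylinder function is the average over cells of its gradient in the continuum, and averaging does not increase $L^q$ or $L^2$ norms. After this replacement all the integrands are bounded continuous functions of $\phi$ that do not depend on $L$. The inequalities therefore pass to the limit.
\qed

\section{Appendix: Optimality of the Exponent.}

We show that the renormalisation does not improve the tails, so that $q$ is the best exponent even in the continuum. Let $\ell(\phi)=\int\phi_1$ be the mean of the first component.

\begin{proposition}
Let $\mu$ be one of the measures of Theorem \ref{main}, or a limit point of them. Then $\log\mu e^{\tau\ell}\ge c\tau^q-C$ for $\tau\ge1$. Consequently $\mu$ satisfies no inequality (LS$_r$) with $1<r<q$.
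\end{proposition}

\noindent\textit{Proof}: For $R>0$ modify $v^\circ$ by adding the constant field $Re_1$ on the time interval $[0,1)$. In dimension three do this before running the recursion in Step 2 of Section 6. That step then gives $\|Z_n\|_4\le C(Q+R)$ and $[l]\le CQ^2(Q+R)$.

In either dimension the resulting drift $v$ satisfies $\cN(v)\le C(1+R^p)$ and $\E\,\ell(X(v))=R$. By (\ref{girs}), Jensen's inequality and (H1),
$$
\log\mu_Le^{\tau\ell}\ge\tau R-\Phi(v)\ge\tau R-C(1+R^p).
$$
Optimising in $R$ gives the lower bound. It passes to limit points, because $|\mu_L\ell|\le C$ and Corollary \ref{conc} make $e^{\tau\ell}$ uniformly integrable.

If (LS$_r$) held, the proof of Corollary \ref{conc} would give $\log\mu e^{\tau\ell}\le\tau\mu\ell+C\tau^r$. For $r<q$ this contradicts the lower bound when $\tau$ is large.
\qed

\end{document}
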